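\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{H}}
\newcommand{\Loc}{\mathrm{C}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\avind}{\overline{\mathrm{ind}}}

\begin{document}

\title[Closed geodesics and finite fundamental group]{On the existence of infinitely many closed geodesics on manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed Riemannian manifold of dimension at least four with finite, or just residually finite, fundamental group has infinitely many closed geodesics. For finite fundamental group, the same holds on complete non-compact manifolds that are convex at infinity, unless the universal cover has the rational cohomology of a point, of $S^2$, or of $S^3$. In contrast with the theorems of Gromoll--Meyer and Asselle--Mazzucchelli, no growth of the Betti numbers of the free loop space is required.
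\end{abstract}

\maketitle

\section{Introduction}

It is an old conjecture that a closed Riemannian manifold of dimension at least two always carries infinitely many closed geodesics, two of them being counted as distinct when their images are. Gromoll and Meyer \cite{GM} proved this for simply connected manifolds whose free loop space has unbounded Betti numbers. By Vigu\'e-Poirrier and Sullivan \cite{VS}, their theorem applies unless the rational cohomology ring is generated by one element. In this remaining case, the conjecture was established for $S^2$ by Bangert \cite{Ban}, Franks \cite{Fra} and Hingston \cite{Hin}, and for generic metrics by Rademacher \cite{Rad}. Two recent preprints treat arbitrary metrics on specific manifolds: the one by OpenAI \cite{OAI} covers the standard spheres and all closed $3$-manifolds, and the one by Chen, Deng and Zhang \cite{CDZ} covers the simply connected compact rank-one symmetric spaces.

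On a non-compact manifold, some control of the metric at infinity is indispensable: the warped product $(\R\times S^d,\diff r^2+e^{2r}g_{S^d})$ has no closed geodesics. Building on work of Benci and Giannoni \cite{BG}, Asselle and Mazzucchelli \cite{AM} extended the Gromoll--Meyer theorem to complete manifolds $M$ without close conjugate points at infinity. They assume that the Betti numbers of the free loop space are unbounded in degrees larger than $\dim(M)$, so that their theorem says nothing, for instance, about $S^d\times\R^k$. The purpose of this paper is to dispense with the assumption on the Betti numbers. At infinity we impose the following condition.

\begin{defn}\label{d:convex}
A complete Riemannian manifold $(M,g)$ is \textbf{convex at infinity} when there is a smooth proper function $\rho:M\to[0,\infty)$ such that, outside some compact set, $\diff\rho$ does not vanish and the Hessian of $\rho$ is positive semi-definite on $\ker(\diff\rho)$.
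\end{defn}

Like the condition in \cite{AM}, this one is void when $M$ is closed. It is satisfied by manifolds with finitely many ends of the form $\diff r^2+g_r$ with $\partial_rg_r\geq0$ and compact cross-section, such as cylindrical ends, conical ends and hyperbolic funnels. It places no restriction on conjugate points.

\begin{thm}\label{t:main}
Let $(M,g)$ be a complete connected Riemannian manifold that is convex at infinity and has finite fundamental group. Assume that its universal cover does not have the rational cohomology of a point, of $S^2$, or of $S^3$. Then $(M,g)$ has infinitely many closed geodesics.
\end{thm}

For closed manifolds of dimension at least four, the cohomological assumption is automatic. Moreover, known results allow us to relax the one on the fundamental group.

\begin{thm}\label{t:closed}
Every closed connected Riemannian manifold of dimension at least four with residually finite fundamental group has infinitely many closed geodesics.
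\end{thm}

Together with the results in dimensions two and three quoted above, this confirms the conjecture for all closed manifolds with residually finite fundamental group, and in particular for all simply connected ones. Besides the manifolds in \cite{OAI,CDZ} of dimension at least four, Theorem~\ref{t:closed} covers exotic spheres, homotopy projective spaces, and simply connected rational homology spheres with arbitrary torsion. Our proofs do not use any result from \cite{OAI,CDZ}.

The general scheme of the argument has clear precedents. One bounds the number of homology classes of a sublevel set of the energy that die at higher levels, shows by Smith theory that this number cannot decrease when the level is multiplied by a prime, and obtains long intervals of levels on which it is maximal. This is the strategy of \cite{OAI,CDZ}, carried out there at the prime $2$. It is akin to the use of the Smith inequality by Shelukhin \cite{She} and by \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. The idea of filling a cycle by lowering its degree and then restoring it with a loop product is also in \cite{OAI,CDZ}, where it rests on \cite{GH,HR}, and the passage from based to free loops by a Mayer--Vietoris argument is in \cite{CDZ}.

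Two ingredients are different here. First, we work at a large odd prime, count only the classes of one parity, and reach a contradiction through the eigenvalues of the reversal of loops. This makes the argument depend on the rational cohomology alone. Second, our filling estimate (Proposition~\ref{p:filling}) does not use Poincar\'e duality, and thus applies to manifolds with boundary. The reversal must play a role, in view of Katok's non-reversible Finsler spheres with finitely many closed geodesics \cite{Zil}.

Some cases remain open. We do not know whether, in Theorem~\ref{t:main}, convexity can be replaced by the absence of close conjugate points at infinity; our filling estimate needs a compact convex core. Euclidean spaces show that the case of a point has to be excluded, whereas the exclusion of $S^2$ and $S^3$ is a limitation of the method. Finally, we prove nothing for fundamental groups that are not residually finite.

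\section{Preliminaries}\label{s:prelim}

Throughout this section, $(M,g)$ is a simply connected complete Riemannian manifold of dimension $n$ that is convex at infinity and has only finitely many closed geodesics. Homology is taken with coefficients in a field, and unnamed maps are induced by inclusions.

\subsection{The compact core}\label{ss:core}

We choose $\rho_0$ so large that $\{\rho<\rho_0\}$ contains the closed geodesics and the compact set of Definition~\ref{d:convex}, and we set $N:=\{\rho\leq\rho_0\}$. This is a compact deformation retract of $M$, and it is $M$ itself when $M$ is closed. Along a unit speed geodesic $\gamma$ near $\partial N$, the function $u=\rho\circ\gamma$ satisfies $u''\geq-A|u'|$ for some constant $A$. By the maximum principle, every sufficiently short geodesic with endpoints in $N$ is contained in $N$.

All paths will be of class $W^{1,2}$, parametrized on $[0,1]$, and contained in $N$. We write $L$ for the length and $E(\gamma)=\int_0^1|\dot\gamma|^2$ for the energy. Let $\Lambda$ be the free loop space of $N$, and $\Omega$ the space of loops based at a fixed interior point $q$. We set
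\[
\Lambda^t:=\{\gamma\in\Lambda\ |\ E(\gamma)^{1/2}<t\},\qquad
\Omega^t:=\{\gamma\in\Omega\ |\ L(\gamma)<t\}.
\]
In each of our path spaces, the inclusion $\{E^{1/2}<t\}\subset\{L<t\}$ is a homotopy equivalence, by reparametrization with constant speed \cite{Ano}. For non-equivariant statements we can thus pass freely from one filtration to the other.

Since short geodesics do not leave $N$, the approximation by broken geodesics \cite[\S16]{Mil} is available. For $t<\infty$ and $k$ large, it deforms $\Lambda^t$ onto an open subset of $N^k$, equivariantly under the rotations of order dividing $k$. The same construction applies to the other path spaces below. In particular, the homology of a finite sublevel set vanishes in large degrees, and its inclusion in a strictly higher sublevel set has finite rank in homology. At a vertex lying on $\partial N$, the anti-gradient of the energy is a positive combination of the directions of the two adjacent segments. Hence its flow preserves $N^k$ in forward time, and Morse theory works on $\Lambda$ as it does for a closed manifold.

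\subsection{Iterated closed geodesics}

The circle $S^1=\R/\Z$ acts on $\Lambda$ by rotation. On the homology of any invariant pair, this gives the operator $\Delta:\Hom_j\to\Hom_{j+1}$ that sends $z$ to the image of $[S^1]\times z$ under the action. It commutes up to sign with equivariant maps and with connecting homomorphisms. It also commutes up to sign with the \textbf{reversal} $\iota(\gamma)(\tau):=\gamma(-\tau)$.

Let $\gamma_1,\dots,\gamma_s$ be the non-iterated closed geodesics, one for each image. The critical circles of $E$ with positive energy are the $S^1\cdot\gamma_i^m$ and the $S^1\cdot\iota(\gamma_i^m)$, for $m\geq1$. The reversal preserves none of these circles, since a curve with $\gamma(\tau)=\gamma(\tau_0-\tau)$ has zero velocity at $\tau_0/2$. We call the numbers $mL(\gamma_i)$ the \textbf{critical levels}. The local homology of a closed geodesic $\gamma$ of length $c$ is $\Loc_*(\gamma):=\Hom_*(\Lambda^c\cup S^1\cdot\gamma,\Lambda^c)$. We denote by $\avind(\gamma_i)\geq0$ the average index of $\gamma_i$. We need the following classical facts from \cite{Bot,GM}; see also \cite[Section~3]{BL} and \cite[Section~2.3]{AM}.

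\begin{itemize}
\item[(M1)] For small $t>0$ we have $\Hom_*(\Lambda^t)\cong\Hom_*(N)$. If $0<t<t'$ and $[t,t')$ contains at most one critical level, then $\Hom_*(\Lambda^{t'},\Lambda^t)$ is the direct sum of the local homologies of the critical circles at that level. This identification is induced by inclusions, so it is compatible with $\Delta$ and $\iota$.
\item[(M2)] The total dimension of $\Loc_*(\gamma_i^m)$ is bounded independently of $m$, and $\Loc_j(\gamma_i^m)=0$ unless $|j-m\,\avind(\gamma_i)|\leq n$.
\item[(M3)] If the characteristic of the field does not divide $m$, then $\ker\Delta=\operatorname{im}\Delta$ on $\Loc_*(\gamma_i^m)$.
\end{itemize}

For (M3), recall that a tubular neighborhood of the critical circle has the form $S^1\times_{\Z/m}\Sigma$ for a slice $\Sigma$. By excision and transfer,
\[
\Loc_*(\gamma_i^m)\cong\Hom_*(S^1)\otimes\Hom_*(\Sigma^-\cup\{\gamma_i^m\},\Sigma^-)^{\Z/m},
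\]
where $\Sigma^-=\Sigma\cap\{E<E(\gamma_i^m)\}$, and $\Delta$ is the multiplication by $[S^1]$ on the first factor.

\subsection{The homology of the loop spaces}

By (M1) and (M2), the rational Betti numbers of $\Lambda$ in degrees larger than $n$ are bounded. Therefore $\Hom^*(N;\Q)$ is generated by at most one element \cite{VS}. For the rest of this section we assume that $N$ does not have the rational cohomology of a point, of $S^2$, or of $S^3$. Then
\[
\Hom^*(N;\Q)=\Q[x]/(x^{h+1}),\qquad d:=\deg(x)\geq2,\quad h\geq1,
\]
where $h=1$ if $d$ is odd, and $(d,h)\neq(2,1),(3,1)$. We set $r:=d-1$ if $d$ is odd, and $r:=(h+1)d-2$ if $d$ is even. In both cases $r$ is even and $r\geq4$.

The group $\pi_{r+1}(N)$ has rank one. We fix a smooth map $f:S:=S^{r+1}\to N$ representing an element of infinite order, with $f(\xi_0)=q$ at a base point $\xi_0\in S$. Its homotopy fiber is
\[
Z:=\{(\xi,\beta)\ |\ \xi\in S,\ \beta\text{ is a path from }q\text{ to }f(\xi)\}.
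\]
If $\iota$ acts on a finite dimensional vector space $V$ in characteristic different from $2$, we call \textbf{signature} of $V$ the integer
\[
\sigma(V):=\dim\ker(\iota-1)-\dim\ker(\iota+1).
\]
It is additive in exact sequences, and it vanishes when $V=V'\oplus\iota V'$.

\begin{lem}\label{l:topology}
For all sufficiently large primes $p$, the following hold with coefficients in $\F_p$.
\begin{itemize}
\item[(i)] $\Hom_*(Z)$ is finite dimensional and vanishes in degrees $\geq r$.
\item[(ii)] The restriction $\Hom^j_{S^1}(\Lambda)\to\Hom^j(\Lambda)$ is surjective for all $j\not\equiv d\pmod 2$.
\item[(iii)] $\sigma(\Hom_j(\Lambda))\neq\sigma(\Hom_{j+1}(\Lambda))$ for all $j=d+lr$ with $l\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
We take $p>h+1$ so large that $\Hom^*(N;\F_p)\cong\F_p[x]/(x^{h+1})$.

The space $Z$ has homology of finite type. Rationally, it is a point if $d$ is odd and a sphere $S^{d-1}$ if $d$ is even. For $p$ large, its Betti numbers over $\F_p$ and over $\Q$ agree in degrees up to $(h+1)d$. Suppose that $\Hom^j(Z;\F_p)\neq0$ for some $j>(h+1)d$, and take the least such $j$. In the Serre spectral sequence of $Z\to S\to N$, the differentials issuing from this group land in fiber degrees between $j-hd+1>d$ and $j-1$, and so they vanish. This contradicts $\Hom^j(S)=0$, and proves (i).

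We now recall the Sullivan model of $\Lambda$ \cite{VS}. If $d$ is odd, it is the free algebra on $x,\bar x$ with zero differential. If $d$ is even, it is the free algebra on $x,y,\bar x,\bar y$ with $\diff y=x^{h+1}$ and $\diff\bar y=-(h+1)x^h\bar x$. Here a bar lowers the degree by one. The dual $\Delta^*$ of $\Delta$ is induced by the derivation $x\mapsto\bar x$, $y\mapsto\bar y$ \cite{VB}. The reversal fixes $x,y$ and changes the signs of $\bar x,\bar y$ \cite{BFG}. For $1\leq i\leq h$ and $l\geq0$, consider the following cocycles $A_{i,l}$ of degree $id+lr$:
\begin{align*}
&A_{1,l}=x\bar x^l, &&\Delta^*A_{1,l}=\bar x^{l+1} &&(d\text{ odd}),\\
&A_{i,l}=x^i\bar y^l+l(h+1)x^{i-1}y\bar x\bar y^{l-1}, &&\Delta^*A_{i,l}=\big(i+l(h+1)\big)x^{i-1}\bar x\bar y^l &&(d\text{ even}).
\end{align*}
The classes $1$, $A_{i,l}$ and $\Delta^*A_{i,l}$ form a basis of $\Hom^*(\Lambda;\Q)$. The reversal acts on $A_{i,l}$ by $(-1)^l$ and on $\Delta^*A_{i,l}$ by $(-1)^{l+1}$.

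The Eilenberg--Moore spectral sequence converging to $\Hom^*(\Lambda;\F_p)$ starts from the Hochschild homology of $\F_p[x]/(x^{h+1})$. Since $p\nmid2(h+1)$, in each total degree this has the same dimension as $\Hom^*(\Lambda;\Q)$. Hence $\Hom^*(\Lambda;\Z_{(p)})$ is torsion free, and the signatures over $\F_p$ and over $\Q$ coincide.

Let $j=d+lr$. Since $0\leq(i-1)d<r$ and $r>2$, the group $\Hom^j(\Lambda;\Q)$ is spanned by $A_{1,l}$, and $\Hom^{j+1}(\Lambda;\Q)$ is zero unless $d=2$, in which case it is spanned by $\Delta^*A_{2,l}$. This proves (iii).

Finally, consider the Serre spectral sequence of the Borel construction of $\Lambda$ with coefficients in $\Z_{(p)}$. Its second page is $\Z_{(p)}[u]\otimes\Hom^*(\Lambda;\Z_{(p)})$, with $\deg(u)=2$ and differential $\pm u\Delta^*$. By the above and by torsion freeness, $\Delta^*$ vanishes in degrees $\not\equiv d\pmod2$ and is injective in positive degrees $\equiv d\pmod2$. Thus, outside the bottom row, the third page is concentrated in total degrees $\not\equiv d\pmod2$. No differential hits the bottom row, because the action has fixed points. Therefore all classes of degree $\not\equiv d\pmod2$ survive. Reducing modulo $p$, we obtain (ii).
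\end{proof}

\subsection{Filling cycles}\label{ss:filling}

We fix a prime $p$ as in Lemma~\ref{l:topology} and use coefficients in $\F_p$. This subsection is devoted to the following estimate.

\begin{prop}\label{p:filling}
There is $\lambda_0>0$ with the following property. For every $\epsilon\in(0,1)$ there are $\lambda\in(0,\lambda_0]$ and $K>0$ such that, for all $j\geq0$ and $t>0$, setting $t':=t+\epsilon\lambda j+K$,
\begin{itemize}
\item[(a)] $\Hom_j(\Lambda^t)\to\Hom_j(\Lambda^{t'})$ is zero if $t\leq(1-\epsilon)\lambda j-K$;
\item[(b)] $\Hom_j(\Lambda,\Lambda^t)\to\Hom_j(\Lambda,\Lambda^{t'})$ is zero if $t\geq\lambda j+K$.
\end{itemize}
\end{prop}

We cover $N$ by open sets $U_1,\dots,U_\kappa$, each carrying a continuous family of paths $\alpha_y$ from $q$ to $y\in U_i$, of length less than a constant $D$. The letter $U$ will stand for any non-empty intersection of these sets; it inherits such a family. If $Y$ is a space or a pair equipped with a map to $N$, we write $Y|_U$ for the preimage of $U$.

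\begin{lem}\label{l:patching}
Let $Y_0\to Y_1\to\dots\to Y_\kappa$ be maps of pairs over $N$. Assume that all the maps $\Hom_i(Y_k|_U)\to\Hom_i(Y_{k+1}|_U)$ with $j-\kappa<i\leq j$ are zero. Then $\Hom_j(Y_0)\to\Hom_j(Y_\kappa)$ is zero.
\end{lem}

\begin{proof}
The Mayer--Vietoris spectral sequence of the cover has $\kappa$ columns. Each map vanishes on its first page in total degree $j$, and hence strictly lowers the associated filtration of $\Hom_j$.
\end{proof}

Given a space $B$ with a map $\pi:B\to N$, and $\ell\in(0,\infty]$, we set
\[
B\langle\ell\rangle:=\{(b,\xi,\beta)\ |\ b\in B,\ \xi\in S,\ \beta\text{ is a path from }\pi(b)\text{ to }f(\xi),\ L(\beta)<\ell\}.
\]

\begin{lem}\label{l:short}
There is $\ell_0\in[1,\infty)$ such that, for every pair $(B,B')$ over $N$, any class in $\Hom_*(B\langle1\rangle,B'\langle1\rangle)$ that vanishes in $\Hom_*(B\langle\infty\rangle,B'\langle\infty\rangle)$ already vanishes in $\Hom_*(B\langle\ell_0\rangle,B'\langle\ell_0\rangle)$.
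\end{lem}

\begin{proof}
Let $Z^\ell:=\{(\xi,\beta)\in Z\ |\ L(\beta)<\ell\}$. By Lemma~\ref{l:topology}(i) and Section~\ref{ss:core}, the map $\Hom_*(Z,Z^\ell)\to\Hom_*(Z,Z^{\ell+1})$ has finite rank. The direct limit of these groups is zero. So for each $\ell$ there is $\ell_1\geq\ell+D$ such that $\Hom_*(Z,Z^{\ell+D})\to\Hom_*(Z,Z^{\ell_1})$ is zero. Concatenating $\beta$ with $\alpha_{\pi(b)}$, and then with its inverse, we obtain maps
\[
(B\langle\infty\rangle,B\langle\ell\rangle)|_U\to B|_U\times(Z,Z^{\ell+D})\to B|_U\times(Z,Z^{\ell_1})\to(B\langle\infty\rangle,B\langle\ell_1+D\rangle)|_U
\]
whose composition is homotopic to the inclusion. By the K\"unneth formula and Lemma~\ref{l:patching}, for each $\ell$ there is $\ell'$, independent of $B$, such that
\begin{equation}\label{e:short}
\Hom_*(B\langle\infty\rangle,B\langle\ell\rangle)\to\Hom_*(B\langle\infty\rangle,B\langle\ell'\rangle)\quad\text{is zero.}
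\end{equation}

Let $Q^\ell$ be the quotient of the singular chain complex of $(B\langle\infty\rangle,B\langle\ell\rangle)$ by that of $(B'\langle\infty\rangle,B'\langle\ell\rangle)$. Applying \eqref{e:short} first to $B'$ and then to $B$ in the associated long exact sequences, we find $\ell_0$, independent of $(B,B')$, such that $\Hom_*(Q^1)\to\Hom_*(Q^{\ell_0})$ is zero. Now $Q^\ell$ is also the quotient of the chain complex of $(B\langle\infty\rangle,B'\langle\infty\rangle)$ by that of $(B\langle\ell\rangle,B'\langle\ell\rangle)$. A class as in the statement therefore comes from $\Hom_{*+1}(Q^1)$, and the lemma follows.
\end{proof}

We cover $S$ by two slightly enlarged open hemispheres $S_\pm$, with $\xi_0$ the center of $S_+$. For $\xi\in S_\pm$, let $\alpha_\pm(\xi)$ be the image under $f$ of a path from $\xi_0$ to $\xi$. We choose these paths continuously in $\xi$, with bounded length, and with $\alpha_+(\xi_0)$ constant. The loops $\omega(\xi):=\alpha_-(\xi)\alpha_+(\xi)^{-1}$, for $\xi\in S_+\cap S_-\simeq S^r$, define a spherical class $\eta\in\Hom_r(\Omega)$.

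By Lemma~\ref{l:topology}(i) and the Wang sequence of $\Omega\to Z\to S$, the Pontryagin product with $\eta$ is an isomorphism $\Hom_{j-r}(\Omega)\to\Hom_j(\Omega)$ for all $j\geq r$. Thus $\Hom_{mr}(\Omega)$ is one-dimensional and spanned by $\eta^m$. Let $\varphi_m\in\Hom^{mr}(\Omega)$ be the dual class, and set
\[
c_m:=\inf\{t>0\ |\ \eta^m\text{ is in the image of }\Hom_{mr}(\Omega^t)\}.
\]
Then $\varphi_m$ restricts to zero on $\Omega^{c_m}$, and $c_m\leq c_{m-1}+c_1$. Moreover $c_m\to\infty$, since the homology of each $\Omega^t$ vanishes in large degrees. We fix $\theta_m\in\Hom_{mr}(\Omega^{c_m+1})$ representing $\eta^m$.

We write $\Hom_j(a,b):=\Hom_j(\Omega^a\cup\Omega^b,\Omega^a)$, with $\Omega^\infty=\Omega$ and $\Omega^t=\varnothing$ for $t\leq0$. The Pontryagin product maps $\Hom_*(\Omega^t)\otimes\Hom_*(a,b)$ to $\Hom_*(a+t,b+t)$. The next lemma says that dividing by $\theta_m$ saves the length $c_m$, up to an error that does not depend on $m$.

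\begin{lem}\label{l:division}
There are constants $C>0$ and $C_m>0$, for $m\geq1$, with the following property. For all $0\leq a<b\leq\infty$, $z\in\Hom_j(a,b)$ and $m\geq1$, there exists
\[
z'\in\Hom_{j-mr}\big(\max\{a-c_m,0\}+C,\ b-c_m+C\big)
\]
such that $z=\theta_mz'$ in $\Hom_j(a+C_m,b+C_m)$.
\end{lem}

\begin{proof}
Let $W$ be the space of triples $(\zeta_1,\xi,\zeta_2)$, where $\xi\in S$, $\zeta_1$ is a path from $q$ to $f(\xi)$, and $\zeta_2$ is a path from $f(\xi)$ to $q$. Its fiber over $\xi_0$ is $X=\Omega\times\Omega$. For $Y=W$ or $Y=X$, and $e\geq0$, let $Y[e]$ be the pair formed by the set $\{L(\zeta_1)+L(\zeta_2)<b+e\}\subset Y$ and by its subset where
\[
L(\zeta_1)+L(\zeta_2)<a+e\qquad\text{or}\qquad L(\zeta_2)<e.
\]
The constants $e_1\leq e_2\leq e_3$ below are independent of $a$, $b$, $z$ and $m$.

\emph{Step 1: the class $1\times z\in\Hom_j(X[0])$ vanishes in $\Hom_j(W[e_1])$ for $e_1=2\ell_0$.} Consider the pair
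\[
B:=\Omega^b\times[0,1],\qquad B':=(\Omega^a\times[0,1])\cup(\Omega^b\times\{1\}),
\]
with the map $\pi(\gamma,\tau)=\gamma(\tau)$. The map $\gamma\mapsto(\gamma,0,\xi_0,q)$, where $q$ stands for the constant path, sends $(\Omega^b,\Omega^a)$ to $(B\langle1\rangle,B'\langle1\rangle)$. Within $(B\langle\infty\rangle,B'\langle\infty\rangle)$, the homotopy $(\gamma,\tau,\xi_0,(\gamma|_{[0,\tau]})^{-1})$ deforms it to a map with values in $B'\langle\infty\rangle$. By Lemma~\ref{l:short}, the image of $z$ vanishes in $\Hom_j(B\langle\ell_0\rangle,B'\langle\ell_0\rangle)$. It remains to apply the map
\[
(B\langle\ell_0\rangle,B'\langle\ell_0\rangle)\to W[2\ell_0],\qquad
(\gamma,\tau,\xi,\beta)\mapsto(\gamma|_{[0,\tau]}\,\beta,\ \xi,\ \beta^{-1}\gamma|_{[\tau,1]}).
\]

\emph{Step 2: division by $\eta^m$.} By Step~1 and the Mayer--Vietoris sequence, the part of $W[e_1]$ over $S_+\cap S_-$ carries a class $v$ that maps to $1\times z$ over $S_+$ and to zero over $S_-$. Over $S_\pm$ we have the maps
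\[
\Phi_\pm:W[e_1]|_{S_\pm}\to X[e_2],\qquad
\Phi_\pm(\zeta_1,\xi,\zeta_2)=(\zeta_1\alpha_\pm(\xi)^{-1},\alpha_\pm(\xi)\zeta_2).
\]
Since $(\Phi_-)_*v=0$, the K\"unneth formula gives $(\xi,\Phi_-)_*v=[S^r]\times w$ for some $w\in\Hom_{j-r}(X[e_2])$. Over $S_+\cap S_-$, the map $\Phi_+$ is homotopic to the composition of $(\xi,\Phi_-)$ with
\[
(\xi,\zeta_1,\zeta_2)\mapsto(\zeta_1\omega(\xi),\ \omega(\xi)^{-1}\zeta_2),
\]
through a homotopy that increases lengths by a bounded amount. The family $\omega^{-1}$ represents $-\eta$. We regard $\eta$ as a class in a fixed sublevel set of $\Omega$, and include $X[e_2]$ in $\Omega\times(\Omega^{b+e_2},\Omega^{a+e_2})$. As $(\Phi_+)_*v=1\times z$ and $r$ is even, we obtain
\begin{equation}\label{e:koszul}
1\otimes z=w\,(\eta\otimes1)-(1\otimes\eta)\,w\qquad\text{in }\Hom_*(\Omega)\otimes\Hom_*(a+e_3,b+e_3).
\end{equation}
Let $w_i:=(\varphi_i\otimes\mathrm{id})w\in\Hom_*(a+e_2,b+e_2)$. Applying $\varphi_i\otimes\mathrm{id}$ to \eqref{e:koszul}, we find $z=-\eta w_0$, and $w_{i-1}=\eta w_i$ for $i\geq1$, in $\Hom_*(a+e_3,b+e_3)$. The classes $\eta^m$ and $\theta_m$ agree in some sublevel set depending only on $m$. Hence, for a suitable $C_m$,
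\[
z=-\theta_mw_{m-1}\qquad\text{in }\Hom_j(a+C_m,b+C_m).
\]

\emph{Step 3: the level of $w_{m-1}$.} Set $c:=c_{m-1}$, $a':=\max\{a-c,0\}+e_2$ and $b':=b-c+e_2$. If $L(\zeta_1)\geq c$, then $L(\zeta_2)\leq L(\zeta_1)+L(\zeta_2)-c$. Therefore $X[e_2]$ is contained in the pair of open sets
\[
\Big((\Omega^c\times\Omega)\cup\big(\Omega\times(\Omega^{a'}\cup\Omega^{b'})\big),\ (\Omega^c\times\Omega)\cup(\Omega\times\Omega^{a'})\Big).
\]
By excision, the homology of this pair is $\Hom_*(\Omega,\Omega^c)\otimes\Hom_*(a',b')$. The class $\varphi_{m-1}$ lifts to $\Hom^*(\Omega,\Omega^c)$. Evaluating a lift on the first factor of $w$, we get a class in $\Hom_*(a',b')$ whose image in $\Hom_*(a+e_2,b+e_2)$ is $w_{m-1}$. Since $c\geq c_m-c_1$, the lemma follows with $C:=e_2+c_1$, after enlarging $C_m$ if necessary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:filling}]
We first prove the statement with $\Omega$ in place of $\Lambda$. Fix $m$ so large that $\delta:=c_m-C\geq(C+1)/\epsilon$, and set
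\[
\lambda:=\frac{\delta}{mr}\leq\lambda_0:=\frac{c_1}{r}.
\]
We say that a class \emph{has level} $t$ if it belongs to $\Hom_*(\Omega^t)$ in case (a), and to $\Hom_*(\Omega,\Omega^t)$ in case (b). Let $z_0$ have degree $j$ and level $t$. We will find classes $z_1,\dots,z_k$, with $k-1\leq j/(mr)$ and $z_k=0$, such that $z_i$ has degree $j-imr$ and level $t-i\delta$, and
\[
z_i=\theta_mz_{i+1}\quad\text{at level }t-i\delta+C_m.
\]
Multiplying by $\theta_m^i$ then gives $\theta_m^iz_i=\theta_m^{i+1}z_{i+1}$ at level $t+i(C+1)+C_m$. Notice that the errors $C_m$ do not add up. Hence $z_0$ vanishes at level
\[
t+(k-1)(C+1)+C_m\leq t+\epsilon\lambda j+C_m,
\]
as required.

In case (b), assume that $t\geq\lambda j+c_m$. For all $i\leq j/(mr)$ we have $t-i\delta\geq c_m$, and Lemma~\ref{l:division} with $(a,b)=(t-i\delta,\infty)$ provides $z_{i+1}$. For $k=\lfloor j/(mr)\rfloor+1$, the class $z_k$ has negative degree and so is zero.

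In case (a), choose $J\geq0$ such that $\Omega^C$ and $\Omega^{C_m}$ have no homology in degrees $\geq J-mr-1$, and assume that $t\leq\lambda(j-J)$. As long as $t-i\delta>0$, the degree of $z_i$ is at least $J$. We apply Lemma~\ref{l:division} with $(a,b)=(0,t-i\delta)$. By the choice of $J$, the resulting relative class lifts to $z_{i+1}\in\Hom_*(\Omega^{t-(i+1)\delta})$, and the identity $z_i=\theta_mz_{i+1}$ holds in absolute homology. For $k=\lceil t/\delta\rceil$, the level of $z_k$ is non-positive, and so $z_k=0$. This proves the statement for $\Omega$.

We now filter $\Lambda$ by length and consider it over $N$ via $\gamma\mapsto\gamma(0)$. Conjugation by the paths $\alpha_y$ gives, for all $t_2\geq t_1+2D$, a factorization up to homotopy of the inclusion
\[
\Lambda^{t_1}|_U\to U\times\Omega^{t_1+2D}\to U\times\Omega^{t_2}\to\Lambda^{t_2+2D}|_U,
\]
and likewise for the pairs $(\Lambda,\Lambda^{t_1})$. The homology of $U$ vanishes in degrees larger than $n$. Let $\lambda$ and $K_0$ be the constants obtained for $\Omega$ with $\epsilon/\kappa$ in place of $\epsilon$, and consider the levels
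\[
t+k\big(\tfrac{\epsilon}{\kappa}\lambda j+K_0+4D\big),\qquad k=0,\dots,\kappa.
\]
Assume that $t$ satisfies the inequality in (a), or the one in (b), for a sufficiently large $K$. Then the first $\kappa$ of these levels, increased by $2D$, satisfy the corresponding inequality for $\Omega$ in all degrees between $j-\kappa-n$ and $j$. By the K\"unneth formula, the inclusions between consecutive levels fulfill the assumption of Lemma~\ref{l:patching}, which gives the conclusion.
\end{proof}

\section{Proofs of the Theorems}

\subsection{Proof of Theorem~\ref{t:main}}

Assume by contradiction that $(M,g)$ has finitely many closed geodesics. The universal cover is a finite cover, so it is convex at infinity and has finitely many closed geodesics as well. We may therefore assume that $M$ is simply connected, which puts us in the setting of Section~\ref{s:prelim}.

We fix an odd prime $p$ for which Lemma~\ref{l:topology} holds, and so large that
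\begin{equation}\label{e:density}
\sum_{\avind(\gamma_i)>0}\frac{2n+5}{p\,\avind(\gamma_i)}<\frac1r.
\end{equation}
From now on the coefficients are in $\F_p$. We call a positive integer $j$ \textbf{admissible} when $j\equiv d\pmod r$ and
\[
|j-m\,\avind(\gamma_i)|>n+2\qquad\text{for all }i\text{ and all }m\in\{0,p,2p,\dots\}.
\]
By \eqref{e:density}, every sufficiently long interval of positive numbers contains an admissible integer. The quantity that we will study is
\[
\nu(t):=\sum_{j\not\equiv d\ (\mathrm{mod}\ 2)}\dim\ker\big(\Hom_j(\Lambda^t)\to\Hom_j(\Lambda)\big),\qquad t>0.
\]

\begin{claim}\label{c:bounded}
There is $T>0$ such that, for all $t>0$, every class in $\Hom_*(\Lambda^t)$ that vanishes in $\Hom_*(\Lambda)$ already vanishes in $\Hom_*(\Lambda^{t+T})$. Moreover, $\nu$ is bounded.
\end{claim}

\begin{proof}
Let $z\in\Hom_j(\Lambda^t)$ vanish in $\Hom_j(\Lambda)$, and let $\epsilon,\lambda,K$ be as in Proposition~\ref{p:filling}. If $t\leq(1-\epsilon)\lambda j-K$, we can apply part (a) to $z$. Otherwise, $t_1:=t+\epsilon\lambda j+2K+\lambda$ is at least $\lambda(j+1)+K$. The image of $z$ in $\Hom_j(\Lambda^{t_1})$ is the boundary of a class in $\Hom_{j+1}(\Lambda,\Lambda^{t_1})$, to which we can apply part (b). In both cases $z$ vanishes at level
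\begin{equation}\label{e:sublinear}
t+2\epsilon\lambda_0j+K_\epsilon,
\end{equation}
where $K_\epsilon$ depends only on $\epsilon$.

Assume that $z\neq0$. Let $c\leq t$ be the infimum of the levels from which $z$ comes, and let $c'\geq t$ be the infimum of the levels at which it vanishes. Applying \eqref{e:sublinear} to preimages of $z$, we get
\begin{equation}\label{e:bar}
0\leq c'-c\leq2\epsilon\lambda_0j+K_\epsilon.
\end{equation}
This bounds $c'-c$ in any bounded range of degrees. If $j>n$, then by (M1) there are closed geodesics of lengths $c$ and $c'$ with non-zero local homology in degrees $j$ and $j+1$ respectively. By (M2), $c=\mu j+O(1)$ and $c'=\mu'j+O(1)$, where $\mu$ and $\mu'$ belong to the finite set of ratios $L(\gamma_i)/\avind(\gamma_i)$ with $\avind(\gamma_i)>0$. We choose $\epsilon$ so that $2\epsilon\lambda_0$ is smaller than the distance between any two distinct ratios. For $j$ large, \eqref{e:bar} forces $\mu=\mu'$, and thus $c'-c=O(1)$. This proves the existence of $T$.

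It follows that $\nu(t)\leq\dim\Hom_*(\Lambda^{t+T},\Lambda^t)$. This is bounded by (M1) and (M2), since $[t,t+T)$ contains a bounded number of critical levels.
\end{proof}

\begin{claim}\label{c:smith}
For all $t>0$ we have $\nu(t)\leq\nu(pt)$. If equality holds, then $\Delta$ vanishes on $\Hom_j(\Lambda^{pt})$ for all $j\equiv d\pmod2$.
\end{claim}

\begin{proof}
We use the superscript $\bullet$ for the direct sum over all degrees $\not\equiv d\pmod2$, and set
\[
P^t:=\operatorname{coker}\big(\Hom^\bullet(\Lambda)\to\Hom^\bullet(\Lambda^t)\big),\qquad
\mathcal P:=\operatorname{coker}\big(\Hom^\bullet_{S^1}(\Lambda)\to\Hom^\bullet_{S^1}(\Lambda^{pt})\big).
\]
Then $\dim P^t=\nu(t)$, and $\mathcal P$ is a non-negatively graded module over $\Hom^*(BS^1)=\F_p[u]$.

The restriction $\mathcal P/u\mathcal P\to P^{pt}$ is injective. Indeed, suppose that a class in $\Hom^\bullet_{S^1}(\Lambda^{pt})$ restricts to an ordinary class coming from $\Lambda$. By Lemma~\ref{l:topology}(ii), we can subtract from it an equivariant class coming from $\Lambda$ so that its restriction becomes zero. By the Gysin sequence, the difference is a multiple of $u$. Since $\mathcal P$ is generated by any homogeneous lift of a basis of $\mathcal P/u\mathcal P$, we obtain
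\begin{equation}\label{e:upper}
\operatorname{rank}_{\F_p[u]}\mathcal P\leq\dim(\mathcal P/u\mathcal P)\leq\nu(pt).
\end{equation}

Let $G=\Z/p\subset S^1$, so that $\Hom^*(BG)=\F_p[u]\oplus e\,\F_p[u]$ with $\deg(e)=1$ and $e^2=0$. The class $e$ restricts to a generator of $\Hom^1(S^1/G)$. By the Leray--Hirsch theorem, $\Hom^*_G(Y)=\Hom^*_{S^1}(Y)\oplus e\,\Hom^*_{S^1}(Y)$ for every $S^1$-space $Y$. The $p$-th iteration identifies $\Lambda^t$ with the fixed point set of $G$ in $\Lambda^{pt}$. Restricting to this set and reducing modulo $e$, we get an $\F_p[u]$-linear map of degree zero
\[
\Psi:\Hom^*_{S^1}(\Lambda^{pt})\to\Hom^*(\Lambda^t)\otimes\F_p[u],
\]
which is natural in $t\in(0,\infty]$. For finite $t$, the space $\Lambda^{pt}$ has a finite dimensional $G$-equivariant model (Section~\ref{ss:core}). By the localization theorem \cite[Chapter~III]{tD}, $\Psi$ becomes an isomorphism after inverting $u$. By naturality, $\Psi$ induces a map $\mathcal P\to P^t\otimes\F_p[u]$, which is surjective after inverting $u$. Hence $\nu(t)\leq\operatorname{rank}\mathcal P$, and \eqref{e:upper} gives $\nu(t)\leq\nu(pt)$.

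If equality holds, $\mathcal P/u\mathcal P\to P^{pt}$ is bijective. Together with Lemma~\ref{l:topology}(ii), this shows that every class in $\Hom^\bullet(\Lambda^{pt})$ is the restriction of an equivariant class. Up to sign, $\Delta^*$ is the Gysin map $\Hom^{j+1}\to\Hom^j_{S^1}$ followed by the restriction, so it vanishes on such classes. The claim follows by duality.
\end{proof}

By Claim~\ref{c:bounded}, the integer-valued function $\nu$ attains its maximum. By (M1), it does so on a whole interval $[t_-,t_+]$ with $0<t_-<t_+$. By Claim~\ref{c:smith}, $\nu$ is maximal on all the intervals
\[
I_k:=[p^kt_-,p^kt_+],\qquad k\geq1,
\]
and
\begin{equation}\label{e:Delta}
\Delta=0\quad\text{on }\Hom_i(\Lambda^t),\qquad\forall\,t\in I_k,\quad i\equiv d\pmod2.
\end{equation}

\begin{claim}\label{c:signature}
For every admissible $j$ and every $k\geq1$, the function
\[
\chi_j(t):=\sigma(\Hom_{j+1}(\Lambda^t))-\sigma(\Hom_j(\Lambda^t))
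\]
is constant on $I_k$.
\end{claim}

\begin{proof}
It is enough to compare two levels $t<t'$ in $I_k$ such that $[t,t')$ contains exactly one critical level. We set $V_i:=\Hom_i(\Lambda^{t'},\Lambda^t)$ and $V_i^0:=\ker(\Delta|_{V_i})$. The reversal permutes the critical circles in pairs. By (M1), $V_*=V_*'\oplus\iota V_*'$ for a graded $\Delta$-invariant subspace $V_*'$. Therefore
\begin{equation}\label{e:free}
\sigma(V_i)=\sigma(V_i^0)=0,\qquad\forall i.
\end{equation}

Let $i\in\{j,j+2\}$, and note that $i\equiv d\pmod 2$ because $r$ is even. We show that the image of $\Hom_i(\Lambda^{t'})\to V_i$ is exactly $V_i^0$. It is contained in $V_i^0$ by \eqref{e:Delta}. Conversely, since $j$ is admissible, (M2) implies that the iterates of order divisible by $p$ do not contribute to $V_i$. By (M3), every $v\in V_i^0$ has the form $v=\Delta v'$ with $v'\in V_{i-1}$. Then $\partial v=\pm\Delta\partial v'$, and this is zero by \eqref{e:Delta}, since $\partial v'\in\Hom_{i-2}(\Lambda^t)$. Hence $v$ comes from $\Hom_i(\Lambda^{t'})$.

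The long exact sequence of the pair thus yields the $\iota$-equivariant exact sequence
\begin{multline*}
0\to V_{j+2}/V_{j+2}^0\to\Hom_{j+1}(\Lambda^t)\to\Hom_{j+1}(\Lambda^{t'})\to V_{j+1}\\
\to\Hom_j(\Lambda^t)\to\Hom_j(\Lambda^{t'})\to V_j^0\to0.
\end{multline*}
The alternating sum of the signatures is zero. By \eqref{e:free}, this means that $\chi_j(t)=\chi_j(t')$.
\end{proof}

To conclude, we show that for a suitable $j$ the homology in degrees $j$ and $j+1$ is entirely created within $I_k$. We fix $\epsilon\in(0,1/3)$ such that $(1+3\epsilon)/(1-3\epsilon)<t_+/t_-$, and we let $\lambda$ be given by Proposition~\ref{p:filling}. The real numbers $j$ satisfying
\[
[(1-3\epsilon)\lambda j,\ (1+3\epsilon)\lambda j]\subset I_k
\]
form an interval whose length and endpoints are proportional to $p^k$. For $k$ large, this interval contains an admissible integer $j$, which is large as well. By Proposition~\ref{p:filling}, for $i\in\{j,j+1\}$ the map $\Hom_i(\Lambda^t)\to\Hom_i(\Lambda)$ is then zero if $t\leq(1-2\epsilon)\lambda j$, and surjective if $t\geq(1+2\epsilon)\lambda j$.

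By (M2), the number of critical levels that carry local homology in degree $j+1$ or $j+2$ is bounded independently of $j$. For $k$ large we can therefore find
\[
t_0\in[(1-3\epsilon)\lambda j,(1-2\epsilon)\lambda j],\qquad
t_1\in[(1+2\epsilon)\lambda j,(1+3\epsilon)\lambda j]
\]
such that neither $[t_0,t_0+T)$ nor $[t_1,t_1+T)$ contains such a level. For $t\in\{t_0,t_1\}$ and $i\in\{j,j+1\}$, the map $\Hom_i(\Lambda^t)\to\Hom_i(\Lambda^{t+T})$ is injective by (M1). By Claim~\ref{c:bounded}, so is $\Hom_i(\Lambda^t)\to\Hom_i(\Lambda)$. Altogether,
\[
\Hom_i(\Lambda^{t_0})=0,\qquad\Hom_i(\Lambda^{t_1})\cong\Hom_i(\Lambda),\qquad i\in\{j,j+1\}.
\]
Hence $\chi_j(t_0)=0$, whereas $\chi_j(t_1)\neq0$ by Lemma~\ref{l:topology}(iii). Since $t_0,t_1\in I_k$, this contradicts Claim~\ref{c:signature}, and Theorem~\ref{t:main} is proved.\qed

\subsection{Proof of Theorem~\ref{t:closed}}

Let $(M,g)$ be as in the statement, and assume that it has finitely many closed geodesics. If $\pi_1(M)$ is finite, the universal cover is a closed orientable manifold of dimension at least four, and we contradict Theorem~\ref{t:main}. So $\pi_1(M)$ is infinite.

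Each non-trivial free homotopy class of loops contains a closed geodesic. Therefore $\pi_1(M)$ is the union of the conjugates of finitely many cyclic subgroups. By a theorem of Barnea, Camina, Ershov and Lewis \cite[Theorem~1.1]{BCEL}, an infinite residually finite group with this property is infinite cyclic or infinite dihedral. Thus $M$ has a cover of degree at most two whose fundamental group is $\Z$. Bangert and Hingston \cite{BH} proved that every closed Riemannian manifold of dimension at least two with fundamental group $\Z$ has infinitely many closed geodesics. Those of the cover project to infinitely many closed geodesics of $(M,g)$, a contradiction.\qed

\end{document}
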